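# A closed four-manifold without focal points and without a nonpositively curved metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed smooth 4-manifold that has a Riemannian metric without focal points but is not homotopy equivalent to any closed Riemannian manifold of nonpositive curvature. This answers a question of Ivanov and Kapovitch. By their theorem on 3-manifolds, the dimension is the lowest possible.

## 1. Introduction

A complete Riemannian manifold has *no focal points* if $\langle J,J'\rangle(s)>0$ for all $s>0$, whenever $J$ is a nonzero Jacobi field with $J(0)=0$. Nonpositive sectional curvature (NPC) implies this condition, which in turn excludes conjugate points.

**Question** ([IK, §7]). Does every closed manifold without focal points admit an NPC metric?

The following was known.

- Gulliver [G] constructed metrics without focal points that have some positive curvature. His closed manifolds also carry negatively curved metrics.
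- The flat torus theorem (O'Sullivan [OS]) and rank rigidity (Watkins [W]) hold without focal points.
- The answer is yes for surfaces, and Ivanov and Kapovitch proved that it is yes in dimension three [IK, Theorem 7.1].
- In September 2026, OpenAI [OA] constructed a closed 3-manifold without *conjugate* points that has no NPC metric. As noted there, it has no metric without focal points either.

To my knowledge, the question has remained open in every dimension above three.

**Theorem.** There is a closed connected 4-manifold $M$ with a smooth metric without focal points such that $\pi_1M$ has no proper cocompact isometric action on a Hadamard manifold.

**Corollary.** For every $n\ge4$, the manifold $M\times \mathbb T^{n-4}$ has no focal points and is not homotopy equivalent to a closed NPC manifold. Thus the answer to the Question is yes exactly in dimensions at most three.

Indeed, products preserve the absence of focal points. If $\pi_1M\times\mathbb Z^k$ acts properly and cocompactly on a Hadamard manifold, the central $\mathbb Z^k$ splits off a factor $\mathbb R^k$, and $\pi_1M$ acts properly and cocompactly on the other factor [BH, II.6–7].

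**Method.** The key idea comes from Sathaye [Sa], who extended work of Davis, Januszkiewicz and Lafont [DJL]. In dimension four, linking at infinity decides whether two periodic flats meet, so the fundamental group dictates their intersections in every NPC metric. Stadler [St] also used intersection patterns of flats, together with product subgroups, to obstruct smoothings.

Here many links are combined to confine four points to very small regions. Further flats prescribe their distances well enough to violate Ptolemy's inequality by a small amount $\varepsilon$. Our own metric realizes these distances using positive curvature of size $\varepsilon$. As in [G], negative curvature shields the positive curvature. A shield of width $\kappa$ works if $\varepsilon\ll\kappa$, and it changes lengths by only $O(\kappa^2)$.

**Conventions.** Fix a sufficiently small $\kappa>0$ and put
$$\varepsilon=\kappa^{3/2},\qquad \eta=\kappa^2 .$$
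Constants $c>0$ and those in $O(\cdot)$ are independent of $\kappa$ and of later parameters. We write $K$ for sectional curvature and $\ell$ for length.

## 2. Three surfaces

All surfaces are orientable. We glue pieces along geodesic edges near which they are flat. All resulting cone angles are at least $2\pi$. Each cone point is smoothed in an arbitrarily small disc by an NPC metric $dr^2+\Phi(r)^2d\theta^2$ with $\Phi$ convex. We use two operations.

- *Adding a handle.* Cut along two opposite sides of a small flat rectangle. Reglue crosswise, so that the rectangle closes up into a flat cylinder. This creates two cone points of angle $4\pi$. The core of the cylinder is a nonseparating closed geodesic.
- *Filling.* To a polygonal boundary component with angles at least $\pi$, attach a flat cylinder and then a flat torus slit along a segment.

### 2.1. A triangle with a short hypotenuse

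Fix closed discs $B\subset B^+$ centred at $(\frac14,\frac14)$, with $B^+$ of radius $\frac1{10}$. Fix a smooth function $\psi$, radial about this centre and supported in $B^+$, such that
$$|\psi|\le1,\qquad \psi\ge0\text{ on }B,\qquad \psi<0\text{ on }\operatorname{int}B^+\setminus B,\qquad \textstyle\iint\psi>0 .$$

Let $\tau=1-C_1\kappa$, where $C_1$ is chosen below. Take a smooth function $k(x,y)=k(y,x)\in[0,1]$ that is supported in $\{|x+y-\tau|\le2\kappa,\ x,y\ge\eta\}$ and equals $1$ on $\{|x+y-\tau|\le\kappa,\ x,y\ge2\eta\}$.

In polar coordinates, give the quadrant $x,y\ge0$ the metric $dr^2+\Phi^2d\theta^2$, where
$$\Phi_{rr}=-(\varepsilon\psi-k)\Phi,\qquad \Phi(0,\theta)=0,\qquad \Phi_r(0,\theta)=1 .$$
Its curvature is $\varepsilon\psi-k$. It is Euclidean near the axes and for $r\le\frac15$. For $r\le2$ we have $\Phi=r+O(\kappa)$ and $\Phi_r=1+O(\kappa)$, with constants independent of $C_1$.

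A unit speed geodesic making angle $\vartheta$ with $\partial_r$ satisfies
$$r'=\cos\vartheta,\qquad \theta'=\frac{\sin\vartheta}{\Phi},\qquad \vartheta'=-\frac{\Phi_r}{\Phi}\sin\vartheta. \tag{1}$$
No $\theta$-derivative of $\Phi$ occurs. By Gronwall's inequality, geodesics in $r\le2$ are $O(\kappa)$-close to straight lines in position and direction, again independently of $C_1$.

Fix $C_1$ so large that the geodesic through $(\frac12,\frac12)$ perpendicular to the diagonal stays in $x+y\ge\tau+4\kappa$. It cuts off a right triangle $\Delta$ that is flat near its boundary. The legs have length $m=1+O(\kappa)$, and the acute angles are $\pi/4+O(\kappa)$. Let $h$ be the length of the hypotenuse.

On a ray ending at radius $r$ on the hypotenuse, $k$ is supported within $O(\kappa)$ of the endpoint. So on the hypotenuse
$$\Phi-r=-\int_0^r(r-\rho)(\varepsilon\psi-k)\Phi\,d\rho=-\varepsilon\int_0^r(r-\rho)\rho\,\psi\,d\rho+O(\kappa^2).$$
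The Euclidean length of the hypotenuse is $\sqrt2\,m+O(\kappa^2)$. Its actual length exceeds this by $\int(\Phi-r)r\theta'^2dl+O(\kappa^2)$. On the line $x+y=1$ we have $r\theta'^2dl=d\theta/(\sqrt2\,r)$. Hence
$$h=\sqrt2\,m-\frac{\varepsilon}{\sqrt2}\iint(1-x-y)\psi\,dx\,dy+O(\kappa^2)\ \le\ \sqrt2\,m-c\varepsilon. \tag{2}$$

### 2.2. A small surface $\Sigma$

Start with the flat cylinder $[-1,1]\times\mathbb R/4\mathbb Z$, with coordinates $(x,y)$. To each boundary circle attach two rectangles of depth $1$, along $|y|\le1$ and $|y-2|\le1$. At each of the four points $(\pm1,\pm1)$, glue a unit square by two adjacent sides to the two free sides issuing from that point.

Each boundary component now consists of two geodesic sides of length $4$, meeting at right angles. Call these sides *ports*. The segments $y=0$ and $y=2$ join midpoints of opposite ports.

Let $c_1$ be the circle $x=0$. Add a handle on the rectangle $|x|\le\frac12$, $|y-3|\le\frac1{10}$, so that its core $c_2$ crosses $c_1$ once. Add six tiny *spare* handles near $(\frac34,3)$. Scale the result by $\eta$ and call it $\Sigma$. Throughout the paper, all spare handles have cores of the same length.

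Let $T_1$ be $\Sigma$ with a flat band of width $4\eta$ and length $\Lambda$ joining the ports of the segment $y=0$. This segment extends to a closed geodesic $\alpha$. Define $T_2$ and a closed geodesic $u$ in the same way from $y=2$. Both $T_1$ and $T_2$ have geodesic boundary.

### 2.3. The surface $S$

Take $T_1$ and a second copy $T_1'$, containing $\Sigma',\alpha',c_1',c_2'$. Identify the central squares of their bands so that the bands form a cross.

Continue the two segments $y=\pm x/4$ of $\Sigma$ straight into the band until they reach its long sides. Do the same in $T_1'$. Each quadrant of the cross now has two endpoints on its boundary. Join them by a thin flat trapezoidal strip whose centre line continues both segments straight.

This creates four triangular holes. Choose $\Lambda$ and the strip lengths so that each hole has sides $m,m,h$, and glue in copies of $\Delta$. At an acute vertex the total angle is
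$$2\pi-\arctan\tfrac14+\tfrac\pi4+O(\kappa)>2\pi .$$
Fill the remaining boundary components to obtain a closed surface $S$. It has $K\le\varepsilon$, and $K\le0$ outside the four copies of $B$.

The segments and centre lines form two simple closed geodesics $\beta_1,\beta_2$. Their arcs between the origins of $\Sigma$ and $\Sigma'$ bound a quadrilateral with diagonals $\alpha$ and $\alpha'$. Each $\beta_i$ consists of a pair of opposite sides. We have
$$\Lambda=2m+O(\eta),\qquad \ell(\beta_i)=2h+O(\eta). \tag{3}$$

The *centre* of $S$ is the union of the parts $x+y\le\tau+\kappa$ of the four triangles and the parts of the bands between them.

**Lemma 1.** Let a curve of geodesic curvature at most $\eta$ start in a copy of $B$, and follow it until it first leaves the centre. It has length at most $3$ and contains a subarc of length $\kappa/4$ on which $K=-1$. Wherever it is within $\kappa$ of one of the two bands, it makes an angle at least $c$ with that band.

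*Proof.* By (1), the curve is $O(\kappa)$-close to a straight line in position and direction. Since $B$ is at a definite distance from both bands, this gives the length and angle bounds. In particular, the curve spends length $O(\eta)$ within $2\eta$ of the bands, in at most two visits. To leave the centre it must cross the strip $|x+y-\tau|\le\kappa$, which takes length at least $\kappa$. Removing those visits leaves a subarc of length $\kappa/4$ where $k=1$. ∎

### 2.4. The surface $T$

The boundary of $T_1\cup_\Sigma T_2$ consists of two bigons, with sides of length $\Lambda$ and angles $3\pi/2$. We attach an annulus to each.

On $[0,\Lambda]\times[0,\infty)$, with coordinates $(x,s)$, choose a smooth $\hat k\in[0,1]$ symmetric under $x\mapsto\Lambda-x$. Require it to be supported in $[\eta,\Lambda-\eta]\times[\eta,\kappa]$ and equal to $1$ on $[2\eta,\Lambda-2\eta]\times[2\eta,\kappa/2]$. Use the metric $ds^2+\Phi^2dx^2$, where
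$$\Phi_{ss}=\hat k\Phi,\qquad \Phi(x,0)=1,\qquad \Phi_s(x,0)=0 .$$
Then $K=-\hat k$, $\Phi\ge1$ and $0\le\Phi_s=O(\kappa)$.

By the analogue of (1), the horizontal geodesic through $(\Lambda/2,2\kappa)$ stays in $s\ge2\kappa$ and cuts off a quadrilateral, which we call a *fin*. Its vertical sides have length $O(\kappa)$. Its top has length at least $\Lambda$, and its top angles are $\pi/2-\vartheta$ with $0<\vartheta=O(\kappa)$.

Take a Euclidean isosceles trapezoid with base $\Lambda$, base angles $\pi/2-\vartheta$, and legs as long as the vertical sides of the fin. Its top has length $\Lambda-O(\kappa^2)$. Glue its legs to those sides. The two tops form a closed geodesic, and the two bases form a bigon with angles $\pi-\vartheta$.

Attach one such annulus to each bigon of $T_1\cup T_2$, with the fin along the band of $\alpha$. Fill the two remaining boundary geodesics. The result is a closed NPC surface $T$.

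Let $\delta$ be the one of these two geodesics on the side $0<y<2$ of $\Sigma$. With $\alpha$ and $u$ oriented in parallel and joined by the arc $0\le y\le2$ of $c_1$,
$$\delta\simeq\alpha u^{-1},\qquad \ell(\delta)-\ell(u)\ge2m-O(\kappa^2). \tag{4}$$

### 2.5. The surface $P$

Plumb two flat cylinders with cores $b_1,b_2$. Plumb two further flat bands across the cylinder of $b_1$. Attach both ends of the first band perpendicularly to one boundary circle of a new flat cylinder, whose other boundary circle we call $z$. Do the same with the second band to get a circle $z'$ of the same length. Fill all other boundary components, add six spare handles, and scale by $\eta$.

This gives an NPC surface $P$ with geodesic boundary $z\sqcup z'$. It contains a geodesic arc from $z$ to $z$ and one from $z'$ to $z'$. Each is perpendicular to the boundary and crosses $b_1$.

In $S$, $T$ and $P$, the spare handles avoid all the named curves and arcs, and these curves and arcs have flat neighbourhoods. The topological types of the surfaces and curves do not depend on $\kappa$.

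## 3. The manifold

### 3.1. Slabs

Let $F$ be a closed surface and $a:F\to[0,1]$ a smooth function. Let $f(t)$ satisfy $0\le f\le2\nu$ and $f'^2\le4\nu f''$, where $\nu>0$ is very small compared with everything chosen so far. A *slab* is $F\times(\text{interval})$ with the metric
$$dt^2+e^{2af}g_F .$$

For vectors $W,J$ with horizontal parts $W^h,J^h$, put $\omega=|W^h\wedge J^h|$ and $w=dt(W)J^h-dt(J)W^h$. Then $|W\wedge J|^2=\omega^2+|w|^2$. The slices are umbilic, with principal curvature $af'$. The Gauss–Codazzi equations give
$$\langle R(J,W)W,J\rangle\le\big(e^{-2af}(K_F-f\Delta_F a)-a^2f'^2\big)\omega^2+2|f'||\nabla a|\,\omega|w|-af''|w|^2 .$$
A smooth nonnegative function on $F$ satisfies $|\nabla a|^2\le Ca$. Absorbing the mixed term, we get
$$\langle R(J,W)W,J\rangle\le\big(e^{-2af}K_F-a^2f'^2+C\nu\mathbf 1_{\operatorname{supp}da}\big)\omega^2-\tfrac12af''|w|^2, \tag{5}$$
where $C$ depends only on $F$ and $a$.

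A geodesic with horizontal speed $\sigma>0$ satisfies
$$\ddot t=af'\sigma^2,\qquad \dot\sigma=-af'\dot t\,\sigma. \tag{6}$$
Its projection to $F$ has geodesic curvature at most $C\nu\le\eta$. Its horizontal unit normal $n$ is parallel, since the derivative of $n$ is orthogonal to $n$, to the velocity and, by umbilicity, to $\partial_t$.

Put $H=\nu^2/4$. We use three slabs.

1. The *bottom slab* is $S\times[0,H]$, with $f=\nu e^{-\nu^2/t}$. The function $a$ equals $1$ near the four discs $B$ and is supported in the interiors of the discs $B^+$. For $t\ge H/4$ we have $f'\ge c/\nu$. By (5), $K\le\varepsilon$ everywhere, and $K\le0$ outside the sets $B\times[0,H/4]$.
2. The *middle slab* is $T\times[-\sqrt\nu,\sqrt\nu]$, with $f=t^2$. In both fins, $a=1$ on $[3\eta,\Lambda-3\eta]\times[3\eta,\kappa/4]$, and $a$ is supported in the interior of $\{\hat k=1\}$. By (5) this slab is NPC, and $K\le-\frac12$ where $a=1$.
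3. The *top slab* is the product $T\times[0,H]$.

Glue the top of the bottom slab to the bottom of the middle slab along $T_1$. Glue the top of the middle slab to the bottom of the top slab along $T_2$ and along a thin flat cylinder around $\delta$. Before gluing, trim a collar of width $\eta/10$ from $T_1$ and $T_2$, so that their boundaries lie in flat regions. Note that $a=0$ near all the gluing regions.

Near a boundary circle of a gluing region, the result is a circle times a flat sector of angle $2\pi$. Replace the tip of the sector by half of a smoothed cone of angle $4\pi$, within a radius much smaller than $\eta H$. This keeps the curvature nonpositive and makes the boundary there smooth and totally geodesic.

Call the resulting 3-manifold $Y$. Its boundary consists of the bottom $S$, the top $T$, and a remaining *free boundary*. The free boundary is convex, and $K\le0$ near it. Each of its components has genus at least two, since it is a union of at least two subsurfaces of positive genus.

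Construct $Y'$ in the same way, gluing $T_1'\subset S$ to $T_1\subset T$.

### 3.2. Closing the free boundary

The next lemma is a variant of the construction in [GB].

**Lemma 2.** Let $G$ be a component of the free boundary and let $0<\zeta<\frac12$. There is a compact NPC 3-manifold $V$, whose boundary is two copies of $G$, with the following properties.

- Its metric smoothly extends that of $Y$ (or $Y'$) across either copy.
- Each copy has a collar $dt^2+\bar g_t$, $0\le t\le1$, with $\partial_t\bar g_t\ge0$.
- Outside the parts $t<\zeta$ of these collars, $K\le-1$.

*Proof.* Every closed orientable surface of genus at least two is the totally geodesic boundary of a compact hyperbolic 3-manifold [F]. Let $g_G$ be the induced metric on $G$, and double that manifold. The stabilizer of a closed totally geodesic surface is separable [L]. So finite covers of the double contain $(G,g_G)$ with arbitrarily wide embedded collars. Cutting along $G$ gives compact hyperbolic manifolds whose two boundary components have arbitrarily wide collars $dt^2+\cosh^2t\,g_G$.

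Extend $Y$ slightly beyond $G$ by the same formulas. After decreasing $\zeta$, the extension is an NPC collar $dt^2+g_t$, $0\le t\le\zeta$. Convexity gives $\partial_tg_t\ge0$ there. Continue the family smoothly so that $g_t=g_G$ for $t\ge1$.

Consider $dt^2+e^{2\varphi(t)}g_t$, with $\varphi$ convex and zero for $t\le0$. The Gauss–Codazzi equations give $K\le-\varphi'^2$ for $t\le\zeta$. They also give $K\le-\varphi'^2+C(1+\varphi')$ everywhere, with $C$ depending only on the family $g_t$.

Take $\varphi'=\mu$ on $[\zeta,1]$, with $\mu$ large. Then the slices are convex, and $K\le-1$ for $t\ge\zeta$. Continue $\varphi$ convexly so that eventually
$$e^{\varphi}=(2\mu)^{-1}\cosh\big(2\mu(t-t_0)\big).$$
Far out, this metric agrees with a wide hyperbolic collar scaled by $(2\mu)^{-1}$. Cut and glue there, at both boundary components. ∎

Let $\bar P$ be a mirror copy of $P$, and form
$$M_0=(S\times P)\ \cup\ \big((Y\sqcup Y')\times S^1\big)\ \cup\ (T\times\bar P).$$
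Here $Y\times S^1$ joins $S\times z$ to $T\times\bar z$, and $Y'\times S^1$ joins $S\times z'$ to $T\times\bar z'$. The metrics match smoothly.

Join two copies of $M_0$ by the manifolds $V\times S^1$, one for each free boundary component. Keep the connected component containing the first copy. It is a closed manifold. The number $\zeta$ will be chosen in §4, in terms of $Y$ and $Y'$ only.

### 3.3. Prescribing lengths

Work in the first copy of $M_0$, and trim a collar of width $\eta/5$ from $\Sigma$ and $\Sigma'$. Over $\Sigma$, the manifold $Y$ is a metric product with an interval of length less than $\eta$. So $M_0$ contains a metric product $\Sigma\times\hat P$, where $\hat P$ consists of $P$ and $\bar P$ joined by a short flat cylinder.

The arc from $z$ to $z$ and its mirror image extend to a closed geodesic $\lambda\subset\hat P$. Consecutive curves of the chain
$$b_2,\ b_1,\ \lambda,\ \bar b_1,\ \bar b_2$$
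cross, and all have length $O(\eta)$. Similarly, $Y'$ gives $\Sigma'\times\hat P'$ and $\lambda'\subset\hat P'$.

We *mark* fourteen curves $\gamma$ and assign a flat torus to each:

- $\gamma\times e\subset S\times P$, for $\gamma=\beta_1,\beta_2,c_1,c_2,c_1',c_2'$;
- $\gamma\times e\subset T\times\bar P$, for $\gamma=u,\delta$;
- $e\times\gamma$ in $\Sigma\times\hat P$ or $\Sigma'\times\hat P'$, for $\gamma=b_1,b_2,\bar b_1,\bar b_2,\lambda,\lambda'$.

In each line, $e$ runs through the cores of different spare handles, with $\Sigma'$ identified with $\Sigma$ in the last line. The tori are disjoint and have flat product neighbourhoods $\mathbb T^2\times D^2$.

Two isometric tori of this kind can be *joined* without creating positive curvature. Remove their neighbourhoods and insert the product of $\mathbb T^2$ with the neck $dr^2+\Phi(r)^2d\theta^2$, where $\Phi$ is positive, convex, and equal to $|r|$ away from $0$.

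Fix $\ell_0\le\eta$ smaller than the length of every marked curve. For each marked $\gamma$, choose an integer $N_\gamma\ge1$ with $|\ell(\gamma)-N_\gamma\ell_0|<\ell_0$. There is a flat torus $E_\gamma$ with a lattice basis $\xi_\gamma,\xi_\gamma'$ such that
$$\ell(\xi_\gamma)=\ell(\xi'_\gamma)=\ell_0,\qquad \ell(N_\gamma\xi_\gamma+\xi'_\gamma)=\ell(\gamma).$$

Add the NPC manifolds $E_\gamma\times Q$, where $Q$ is a flat torus with enough spare handles. Join the torus assigned to $\gamma$ to $(N_\gamma\xi_\gamma+\xi_\gamma')\times e$. Join tori of the forms $\xi_\gamma\times e$ and $\xi'_\gamma\times e$ in a chain, so that all the curves $\xi_\gamma,\xi'_\gamma$ become freely homotopic. Use a new spare core $e\subset Q$ for every torus.

This defines $M$. None of these surgeries takes place over the centre of $S$ or over the fins of a middle slab.

Write $F^\circ$ for a surface $F$ with thin open cylinders around its spare cores removed. The products
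$$S^\circ\times P^\circ,\qquad \Sigma^\circ\times\hat P^\circ,\qquad \Sigma'^\circ\times\hat P'^\circ,\qquad T^\circ\times\bar P^\circ$$
survive in $M$. We call them *blocks*. Every factor of a block is connected, has convex boundary, has nonabelian free fundamental group, and contains two crossing closed geodesics. Sliding a marked curve $\gamma$ through its block to its own spare handle shows that it is freely homotopic in $M$ to $N_\gamma\xi_\gamma+\xi'_\gamma$.

## 4. The metric has no focal points

Let $\mathcal R$ be the Jacobi operator along a geodesic. A *barrier* on $[s_0,0]$, where $s_0<0$, is a piecewise $C^1$ field $A\ge0$ of symmetric endomorphisms, with only downward jumps, such that
$$A(s_0)=0,\qquad A'+A^2+\mathcal R\le0. \tag{7}$$

**Lemma 3.** If every unit speed geodesic has a barrier on some interval $[s_0,0]$, there are no focal points.

*Proof.* Otherwise some nonzero Jacobi field $J$ vanishes at a time $s_*<0$, and $0$ is the first later zero of $\langle J,J'\rangle$. The function $\mathcal E=\langle J,J'\rangle-\langle AJ,J\rangle$ jumps only upward and satisfies $\mathcal E'\ge|J'-AJ|^2$. If $s_0>s_*$, then $\mathcal E(s_0)>0$. If $s_0\le s_*$, then $\mathcal E>0$ just after $s_*$. In both cases $\langle J,J'\rangle(0)\ge\mathcal E(0)>0$, a contradiction. ∎

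**Proposition 4.** $M$ has no focal points.

*Proof.* Let $\gamma$ be a unit speed geodesic. If $\mathcal R\le0$ near time $0$, take $A=0$. So we may assume that $\gamma(0)$ lies over a disc $B$, either in $S\times P$ or at height $t\le H/4$ in a bottom slab times $S^1$. By (5), we may also assume that its speed $\sigma$ in the $S$-direction is positive.

Put $H_1=(1-\eta)H$. Let $\mathcal L$ be the union of $S\times P$ and the parts $t\le H_1$ of the two bottom slabs times $S^1$. Set $f=0$ on $S\times P$.

While $\gamma$ is in $\mathcal L$ over the centre, let $l$ be horizontal arclength, and consider
$$A=\sigma v(l)\,n\otimes n,\qquad v\ge0 .$$
By (5) and (6), for small $\nu$,
$$A'+A^2+\mathcal R\le\Big[\sigma^2\big(v'+v^2+K_S+\tfrac\varepsilon2\big)-af'\dot t\,\sigma v-\tfrac12af''\dot t^2\Big]\,n\otimes n .$$
Since $|af'\dot t\,\sigma v|\le\sigma^2v^2+\frac12af''\dot t^2$, the inequality in (7) holds whenever
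$$v'+2v^2+K_S+\varepsilon/2\le0. \tag{8}$$

Follow $\gamma$ backward. Lemma 1 applies to its projection. By (6), $\sigma$ decreases only while the backward geodesic is rising in a slab, and such a rise reaches $H_1$ in finite time. So one of two cases occurs.

**Case 1: it stays in $\mathcal L$ until its projection has traversed the subarc given by Lemma 1.**

Start the barrier at the far end of that subarc. Then $l$ runs over $[0,l_0]$ with $l_0\le4$, and $K_S=-1$ for $l\le\kappa/4$. Put
$$v=\min\{l/4,\ 2\varepsilon(l_0-l)\}.$$
The increasing part has length $O(\varepsilon)<\kappa/4$, so (8) holds there. On the decreasing part it holds because $K_S\le\varepsilon$ and $v=O(\varepsilon)$.

**Case 2: before that, it reaches height $H_1$ at a time $s_1<0$.**

Say this happens in $Y\times S^1$. On $[s_1,0]$ use $v=2\varepsilon(l_0-l)$, where $l_0$ is the value of $l$ at time $0$. Then $A\le8\varepsilon\sigma\,n\otimes n$ just after $s_1$.

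Let $\gamma_Y$ be the three-dimensional component of $\gamma$, followed backward from $s_1$ at unit speed.

*Claim. Within length $3$, and while remaining in $Y$ or an adjacent $V$, the geodesic $\gamma_Y$ traverses a subarc of length $\kappa/8$ on which $K\le-\frac12$.*

Assume the Claim. Let $l\in[0,l_1]$ now be three-dimensional arclength from the far end of that subarc to time $s_1$. Let $\sigma_Y\ge\sigma$ be the constant three-dimensional speed of $\gamma$, and let $\Pi$ be orthogonal projection to the three-dimensional factor. Put
$$A=\sigma_Y\min\{l/4,\ 8\varepsilon+2\varepsilon(l_1-l)\}\,\Pi .$$
Since $K\le\varepsilon$ everywhere, (7) holds as in Case 1. The jump at $s_1$ is downward, so we have a barrier.

*Proof of the Claim.* Consider all geodesic segments in $Y$ of length at most $1$ that start at height $H_1$ in the bottom slab and end on the free boundary. They form a compact family. None ends tangentially, because a geodesic in $Y$ tangent to the convex boundary lies in the boundary. So their final normal speeds have a positive lower bound. Choose $\zeta$ below this bound and the corresponding bound for $Y'$.

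Suppose $\gamma_Y$ meets the free boundary within length $1$. The collar coordinate of $V$ is convex along it. So it passes $t=\zeta$ within a further length $1$, and then runs for length at least $\frac12$ where $K\le-1$. This proves the Claim in that case.

Suppose instead that it does not meet the free boundary within length $1$. The backward geodesic has risen from height at most $H/4$ to height $H_1$ over horizontal length at most $4$. By (6) its slope is nondecreasing, so the slope is now at least $H/8$. If it stayed in the bottom slab, it would reach the top within length $O(\eta)$.

It must therefore enter, within length $O(\eta)$, the part of the two lower slabs lying over the $\eta$-neighbourhood of the band of $\alpha$. It enters at distance at least $2\kappa$ from the ends of the band. There $Y$ is the product of an interval along the band with a cross-section $D$. The surface $D$ is an NPC disc with convex boundary and diameter $O(\eta)$. It has four arms, two in each slab.

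By Lemma 1, the speed of $\gamma_Y$ in $D$ is at least $c$. Geodesics of $D$ minimize length, so $\gamma_Y$ leaves this region within length $O(\eta)$. The distance from the bottom edge of $D$ is convex and is increasing along $\gamma_Y$ at rate at least $cH$. If $\gamma_Y$ left through an arm of the bottom slab, it would therefore meet the free boundary within length $O(\eta)$.

So it leaves through an arm of the middle slab. It is then over a fin, at $s=\eta$, with $\dot s^2+\dot t^2\ge c^2$. By (6), its horizontal speed changes only by a factor $1+O(\nu)$ in this slab. If $|\dot t|\ge c/2$, it would meet the free boundary within length $O(\sqrt\nu)$. Hence $\dot s\ge c/2$.

Its projection, which has geodesic curvature at most $\eta$, thus crosses the fin at a definite angle. After length $O(\eta)$ it enters the set $a=1$ and remains there for length $\kappa/8$. On that set $K\le-\frac12$. This proves the Claim and the Proposition. ∎

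## 5. The obstruction

Since $M$ has no conjugate points, it is aspherical, and any two points of $\tilde M$ are joined by a unique geodesic. The blocks have convex boundary, so their universal covers embed in $\tilde M$, and their fundamental groups embed in $\pi=\pi_1M$.

Suppose $\pi$ acts properly and cocompactly on a Hadamard manifold $X$. As $\pi$ is torsion-free, $X/\pi$ is a closed manifold homotopy equivalent to $M$. In particular, $\dim X=4$.

Write $|g|$ for translation length in $X$, and $\operatorname{Min}(g)$ for the union of the axes of $g$. Scale $X$ so that the conjugate elements $\xi_\gamma,\xi_\gamma'$ all have translation length $\ell_0$. Translation length is a seminorm on each abelian subgroup, so $|N_\gamma\xi_\gamma+\xi'_\gamma|$ is within $\ell_0$ of $N_\gamma\ell_0$. Thus
$$\big|\,|\gamma|-\ell(\gamma)\,\big|\le2\eta\qquad\text{for every marked curve }\gamma. \tag{9}$$

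### 5.1. Linking

This is the form of Sathaye's linking argument that we need.

**Lemma 5.** Let $I,I'\cong\mathbb Z^2$ be subgroups of $\pi$ with $I\cap I'=1$. Suppose they act cocompactly on flats $E,E'\subset\tilde M$ and on flats $E_X,E'_X\subset X$, respectively. Then $E$ meets $E'$ if and only if $E_X$ meets $E_X'$.

*Proof.* The following remarks apply in either space. Since $I\cap I'=1$, bounded neighbourhoods of the two flats have bounded intersection. So the flats are disjoint or meet transversally at one point.

Squared distance from a point is strictly convex, so the normal exponential map of the second flat is a homeomorphism. The complement of that flat is therefore homotopy equivalent to a circle, and it retracts onto the complement of any $r$-neighbourhood. A large circle in the first flat is essential in this complement exactly when the flats meet.

Take equivariant homotopy inverse maps between $\tilde M$ and $X$. They are quasi-isometries, their composites are boundedly homotopic to the identity, and they carry each flat into a bounded neighbourhood of its counterpart.

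Suppose $E_X\cap E'_X=\emptyset$, and fix a large $r$. The image of a sufficiently large circle in $E$ is homotopic to a loop in $E_X$, outside the $r$-neighbourhood of $E'_X$. It is therefore null-homotopic outside that neighbourhood. Mapping back shows that the circle is null-homotopic in $\tilde M\setminus E'$. So $E\cap E'=\emptyset$. The converse is symmetric. ∎

### 5.2. Blocks

We use the splitting theorem of Schroeder, in the form given by Monod [Mo, Corollary 10]:

> If $\Gamma_1\times\Gamma_2$ acts isometrically on a proper CAT(0) space with no fixed point at infinity, then it preserves a nonempty closed convex subset that splits equivariantly as a product $Z_1\times Z_2$ of $\Gamma_i$-spaces.

**Lemma 6.** Let $F_1\times F_2$ be a block, with group $\Gamma_1\times\Gamma_2$. This group preserves a convex product $Z_1\times Z_2\subset X$ with $\dim Z_i=2$. The following hold in each factor, for arbitrary choices of axes.

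1. Axes of noncommuting elements meet in $Z_i$ if and only if they meet in $\tilde F_i$.
2. Suppose three disjoint axes of pairwise noncommuting elements cross a fourth axis in $\tilde F_i$. Then the middle one is also the middle one in $Z_i$.
3. Suppose axes of $g$ and $g'$ cross an axis of $g_0$ in $\tilde F_i$, where $g=g'$ is allowed. Then in $Z_i$ the two crossing points on an axis of $g_0$ are at distance at most $N|g_0|$. The number $N$ depends only on the topological data $(F_i,g,g',g_0)$.

*Proof.* Suppose $\Gamma_1\times\Gamma_2$ fixes a point at infinity. Its generators have bounded displacement along a ray. Choose distinct elements $\gamma_j\in\pi$ that carry a fixed compact set over points of this ray. By properness, two of them conjugate the generators in the same way. This gives an element $g\ne1$ centralizing $\Gamma_1\times\Gamma_2$.

The latter group has trivial centre, so $\Gamma_1\times\Gamma_2\times\langle g\rangle$ acts properly on $\operatorname{Min}(g)=Z\times\mathbb R$. Hence $\Gamma_1\times\Gamma_2$ acts freely and properly on the relative interior of $Z$, a contractible manifold of dimension at most three. By Scott's theorem [Sc], finitely generated subgroups of 3-manifold groups are finitely presented. This fails for a product of two nonabelian free groups, a contradiction.

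So the splitting theorem applies. Each $Z_i$ is a totally geodesic convex submanifold, possibly with boundary. It has dimension at least two, because $\Gamma_i$ cannot act properly on an interval. Thus both dimensions equal two.

(1) Take pairs $g,g'\in\Gamma_1$ and $b,b'\in\Gamma_2$ with crossing axes in $\tilde F_1$ and $\tilde F_2$. Lemma 5 for $\langle g,b\rangle$ and $\langle g',b'\rangle$ shows that both pairs cross in $Z_1$ and $Z_2$. Now keep one pair fixed and apply Lemma 5 with an arbitrary noncommuting pair in the other factor.

(2) Let $L_1,L_2,L_3$ cross $L$ in this order in $\tilde F_i$, and let $L^\pm$ be the endpoints of $L$. Let $g_2$ translate $L_2$. For large $j$, the limit point $g_2^jL^+$ lies between $L_2$ and $L_3$. Endpoint pairs of axes are dense among pairs of limit points. So there is an axis with endpoints near $L^-$ and $g_2^jL^+$. It meets $L_1$ and $L_2$ but not $L_3$.

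By (1), the same holds in the planar surface $Z_i$. So $L_3$ does not separate $L_1$ from $L_2$ there, and it is not the middle line. By symmetry, neither is $L_1$.

(3) For large $N$, the axis of $g'$ in $\tilde F_i$ is disjoint from, and lies between, the $g_0^{\pm N}$-translates of the axis of $g$. This condition depends only on the cyclic order of endpoints. Apply (2). ∎

We use (3) only for finitely many configurations whose topological types are independent of $\kappa$. In each, $g_0$ is a marked curve of length $O(\eta)$. By (9), the resulting distances are $O(\eta)$.

### 5.3. The diagonals are long

Fix a lift of $\Sigma^\circ\times\hat P^\circ$. Choose crossing lifts of $c_1,c_2$, and lifts of $b_2,b_1,\lambda,\bar b_1,\bar b_2$ in which consecutive members cross. Take the crossings of $\lambda$ with $b_1$ and $\bar b_1$ on the two sides of a single passage from $P$ to $\bar P$. We use the same letters for the corresponding elements of $\pi$.

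These choices determine overlapping lifts of the blocks $S^\circ\times P^\circ$ and $T^\circ\times\bar P^\circ$. Let $X_S,X_\Sigma,X_T\subset X$ be the three products given by Lemma 6.

Choose $\alpha\in\pi_1S^\circ$ and $u\in\pi_1T^\circ$ with axes crossing that of $c_1$, based as in (4). The curves $\alpha$, $u$ and $\delta$ all slide through the gluing regions into the middle slab. The homotopy in (4) avoids the spare handles. Thus $\alpha u^{-1}$ is conjugate to $\delta$ in $\pi$.

Put
$$\Omega=\operatorname{Min}(c_1)\cap\operatorname{Min}(c_2)\cap\operatorname{Min}(b_1)\cap\operatorname{Min}(b_2),$$
and define $\bar\Omega$ in the same way with $\bar b_1,\bar b_2$. We need three facts.

**(a)** Each of the sets $\Omega\cap X_S$, $(\Omega\cup\bar\Omega)\cap X_\Sigma$ and $\bar\Omega\cap X_T$ has diameter $O(\eta)$. Indeed, the coordinates of their points are crossings of axes of short marked curves. One passes from any such crossing to any other by changing one axis at a time, along the chain $c_1,c_2$ or the chain $b_2,b_1,\lambda,\bar b_1,\bar b_2$. Lemma 6(3) bounds each step.

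**(b)** The sets $\Omega\cap X_S\cap X_\Sigma$ and $\bar\Omega\cap X_\Sigma\cap X_T$ are nonempty. For the first, take a $\langle c_1,b_1\rangle$-flat in $X_S$ and a $\langle c_2,b_2\rangle$-flat in $X_\Sigma$. The corresponding flats in $\tilde M$ meet, so these meet by Lemma 5. The second case is the same.

**(c)** The set $\bar\Omega\cap X_T$ is within $O(\eta)$ of an axis of $u$. This is Lemma 6(3), since $u$ and $c_2$ both cross $c_1$.

It follows that every $x\in\Omega\cap X_S$ is within $O(\eta)$ of an axis of $u$. Hence
$$|\delta|\le d(x,\alpha x)+d(x,ux)\le d(x,\alpha x)+|u|+O(\eta).$$

Let $Z$ be the factor of $X_S$ on which $\pi_1S^\circ$ acts. By (4) and (9),
$$d(p,\alpha p)\ge2m-O(\kappa^2) \tag{10}$$
whenever $p\in Z$ is a crossing of axes of $c_1$ and $c_2$. Using $Y'$, the same argument proves (10) for $\alpha',c_1',c_2'$ in the same space $Z$.

### 5.4. The sides are short

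Choose the lifts so that the quadrilateral of §2.3 has vertices $q_1,q_2,q_3=\alpha q_1,q_4=\alpha'q_2$. Here $q_1$ lies on the axis $L_1$ of $c_1$, and $q_2$ lies on the axis $L_2$ of $c_1'$.

In $Z$, choose a crossing $p_1$ of axes of $c_1,c_2$ and a crossing $p_2$ of axes of $c_1',c_2'$. Put $p_3=\alpha p_1$, $p_4=\alpha'p_2$ and $d_{ij}=d(p_i,p_j)$. By (10),
$$d_{13},\,d_{24}\ge2m-O(\kappa^2).$$

The side $q_1q_2$ continues straight through $q_2$ along the translate by $\alpha'^{-1}$ of the opposite side $q_4q_3$. So it lies on an axis of $\beta=\alpha'^{-1}\alpha$, which represents $\beta_1$ or $\beta_2$. This axis crosses the disjoint lines $L_1,L_2,\beta L_1$ in that order.

By Lemma 6(2), an axis of $\beta$ in $Z$ crosses the corresponding lines in the same order. By Lemma 6(3), it does so within $O(\eta)$ of $p_1,p_2,\beta p_1$. Since $d(p_2,\beta p_1)=d_{34}$, equations (3) and (9) give
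$$d_{12}+d_{34}\le|\beta|+O(\eta)\le2h+O(\kappa^2).$$
The other curve $\beta_i$ gives the same bound for $d_{23}+d_{41}$.

Ptolemy's inequality holds in every CAT(0) space. Indeed, any quadrilateral there has a Euclidean comparison quadrilateral with the same sides and no shorter diagonals [BH, II.1.11]. Therefore
$$\big(2m-O(\kappa^2)\big)^2\le d_{13}d_{24}\le d_{12}d_{34}+d_{23}d_{41}\le2\big(h+O(\kappa^2)\big)^2 .$$
Thus $h\ge\sqrt2\,m-O(\kappa^2)$. But (2) says that $h\le\sqrt2\,m-c\kappa^{3/2}$. For small $\kappa$ this is a contradiction.

So $\pi$ has no proper cocompact action on a Hadamard manifold. Together with Proposition 4, this proves the Theorem. ∎
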